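\documentclass[twoside,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\p{\partial}
\newcommand\ep{\varepsilon}
\newcommand\cM{\mathcal M}
\newcommand\cP{\mathcal P}
\newcommand\cL{\mathcal L}
\newcommand\cD{\mathcal D}
\newcommand\cJ{\mathcal J}
\newcommand\sd{\mathsf d}
\newcommand\ol{\overline}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title[FENE model from Brownian dumbbells]{The FENE dumbbell model as a global-in-time limit of Brownian dumbbells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The FENE dumbbell model couples the Navier-Stokes equation to a Fokker-Planck equation, and is meant to describe many small elastic molecules in a solvent. In this paper we derive it from such molecules, for all time and for large data. We consider $n$ Brownian dumbbells of length $\ell$, whose beads exchange momentum with the solvent over a distance $\ep$. Suppose that $\ell\ll\ep\ll1$ and that $n$ exceeds a fixed power of $1/(\ep\ell)$. Then, for every $b>2$, in every dimension and on every time interval, the velocity, the stress and the empirical distribution converge to the set of global weak solutions. The initial velocity is only square integrable, and no regularity of the limit is assumed. No boundary condition is imposed on the molecules, yet the limit vanishes like $d^\alpha$ at distance $d$ from full extension, for every $\alpha<b/2$. For an arbitrary ratio $\ell/\ep$ we prove convergence as long as a strong solution exists, and for all time if the polymer concentration stays bounded outside sets of vanishing measure.
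\end{abstract}
\maketitle

\section{Introduction}
Fix an integer $N\ge2$ and a number $b>2$. A dumbbell is a pair of beads joined by a spring. Its state $z=(x,m)$ consists of a center $x\in\T^N=\R^N/\mathbb Z^N$ and an elongation $m\in B:=B(0,\sqrt b)$. The FENE spring has the potential
\[
U(m)=-\frac b2\log\Big(1-\frac{|m|^2}{b}\Big),\qquad m\in B .
\]
In suitable units, the velocity $v(t,x)$ of a polymer solution and the distribution $f(t,x,m)$ of its dumbbells are expected to satisfy (see \cite{BCAH})
\begin{subequations}\label{fene}
\begin{gather}
\p_tv+(v\cdot\nabla)v+\nabla p=\Delta v+\nabla\cdot\tau,\qquad\nabla\cdot v=0,\label{fene1}\\
\p_tf+v\cdot\nabla f+\nabla_m\cdot(\nabla v\,m f)=\tfrac12\nabla_m\cdot(\nabla_mf+f\nabla U),\label{fene2}\\
\tau=\int_B\nabla U\otimes m\,f\,dm .
\end{gather}
\end{subequations}

Because $\nabla U$ is singular on $\p B$, these equations do not determine $f$ by themselves. Liu and Shin \cite{LS} constructed a local smooth solution for each prescribed boundary value $q$ of $f/(b-|m|^2)$. They showed that, among nonnegative $q$, only $q=0$ gives a probability density. Masmoudi \cite{M13} later constructed global weak solutions for large data. It is not known whether smooth data produce smooth solutions, even when $N=2$.

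Behind the choice of a boundary condition and of a solution concept lies a question about the molecules themselves. Do they follow \eqref{fene}, with which behavior at $\p B$, and do they go on following it if a singularity forms? The last part is the difficult one. The stretching term $\nabla v\,mf$ is a product of two quantities which converge only weakly, so microscopic oscillations could survive in the limit and change the equation.

We study $n$ dumbbells with beads at $r_i^\pm=x_i\pm\ell m_i/2$. The spring exerts the force $F_i^\pm=\mp(n\ell)^{-1}\nabla U(m_i)$ on a bead. Each bead is dragged by the solvent, is shaken by a Brownian force, and passes the spring force on to the solvent:
\begin{subequations}\label{part}
\begin{gather}
dr_i^\pm=\Big(u_\ep(r_i^\pm)+\frac{n\ell^2}{4}F_i^\pm\Big)dt+\frac{\ell}{\sqrt2}\,dB_i^\pm,\label{part1}\\
\p_tu+(u_\ep\cdot\nabla)u+\nabla p=\Delta u+\sum_{i,\pm}F_i^\pm J_\ep(\cdot-r_i^\pm),\qquad\nabla\cdot u=0 .\label{part2}
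\end{gather}
\end{subequations}
Here $J_\ep=\ep^{-N}J(\cdot/\ep)$, where $J$ is a smooth even probability density supported in the unit ball, and $u_\ep=J_\ep*u$. The $B_i^\pm$ are independent Brownian motions. The coefficients obey Einstein's relation at temperature $1/n$, and make the relaxation time and the polymer viscosity of order one. The convection term is regularized as in Leray's work, so that \eqref{part} is uniquely solvable. Two-way coupled systems of this kind are used to simulate polymer flows \cite{PS}.

We have two aims:
\begin{itemize}
\item[(1)] to pass from \eqref{part} to \eqref{fene} on every time interval, without assuming that \eqref{fene} has a smooth solution;
\item[(2)] to read off the behavior at $\p B$ from the molecules, instead of prescribing it.
\end{itemize}
We reach both when the dumbbells are short compared with the coupling length, $\ell\ll\ep$. For other ratios, dumbbells with different elongations drift apart and may crowd together. We then reach both aims as long as a strong solution exists, and for all time provided that no overcrowding occurs. We have not been able to exclude overcrowding after a singularity.

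The proof has two parts. We first show that, with high probability, the dumbbells behave as if they were independent in the velocity field which they have themselves created. This step loses only powers of $\ep\ell$. We then show that oscillations cannot develop. For this purpose we cut the distribution along a supersolution $A(t)e^{-\gamma U}$, $\gamma<1$, of the Fokker-Planck operator. Below the cut a weighted quadratic estimate applies. Above it, the spring energy balances the work of the velocity oscillations.

The paper is arranged as follows. Section 2 contains the results. Section 3 treats the Fokker-Planck operator in a given flow, and Section 4 reduces the particle system to it. The limit of the coupled system is taken in Section 5. Section 6 concerns arbitrary ratios $\ell/\ep$, and Section 7 lists what remains open.

\medskip
We close the introduction with comments on earlier work.

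Local strong solutions of \eqref{fene} are studied in \cite{JLL04,M08,LS}, and the threshold $b=2$ in \cite{LL}. Global weak solutions are due to Lions and Masmoudi \cite{LM} in the co-rotational case and to Masmoudi \cite{M13} in general. The latter paper is the closest to Section 5. From it we take the idea of isolating the part of the velocity which is driven by the stress, and of propagating a defect along the flow of DiPerna and Lions \cite{DL}. Its estimate of the defect is written for a pointwise stress and a bounded concentration. Neither is available for dumbbells of finite size, and we use a different estimate. Regularized kinetic models with center-of-mass diffusion are analyzed by Barrett and S\"uli \cite{BS}.

Convergence of stochastic approximations was proved for Hookean dumbbells in shear flow in \cite{JLL02,ELZ}; see the survey \cite{LBL}. H\"ofer, Leocata and Mecherbet \cite{HLM} derived the elastic stress of Brownian rigid particles whose motion is not coupled to the fluid. Duerinckx \cite{D} derived a Doi-type model for non-Brownian particles at small volume fraction. The scaling of \eqref{part} is a moderate interaction in the sense of Oelschl\"ager \cite{O}, and was used for point particles in a fluid in \cite{FLR}. The idea of proving a law of large numbers uniformly over a class of drifts, by means of metric entropy, appears in Holding \cite{H}. A particle limit toward global weak solutions is known for the Navier-Stokes equation, from lattice gases \cite{QY}. We know of no earlier result of this type for the FENE model.

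\section{Main results}
The data are fixed throughout, and satisfy
\begin{equation}\label{data}
v_0\in L^2(\T^N),\quad\nabla\cdot v_0=0,\qquad 0\le f_0\le C_0e^{-U},\quad\int_Bf_0(x,m)\,dm=1 .
\end{equation}
In \eqref{part} we take $u(0)=v_0$, and the $z_i(0)$ are independent with law $f_0$ and independent of the Brownian motions. We fix an arbitrary $T<\infty$. Constants $c,C$ may depend on $N,b,J,T$ and the data, but never on $n,\ep,\ell$. We use the following notation.
\begin{itemize}
\item $Q=(0,T)\times\T^N$, $(\nabla v)_{jk}=\p_kv_j$, and $\|\cdot\|$ is the norm of $L^2(\T^N)$.
\item $M=e^{-U}/\int_Be^{-U}$, and $L^2_M$, $H^1_M$ are the spaces with weight $M$.
\item $\mu_t=\frac1n\sum_i\delta_{z_i(t)}$ is the empirical distribution.
\item For a vector field $W$,
\[
W^x(z)=\frac{W(x+\frac\ell2m)+W(x-\frac\ell2m)}2,\qquad W^m(z)=\frac{W(x+\frac\ell2m)-W(x-\frac\ell2m)}\ell .
\]
If $\nabla\cdot W=0$, then $\nabla_x\cdot W^x=\nabla_m\cdot W^m=0$.
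\item For a measure $\nu$ on $\T^N\times B$,
\[
S[\nu](y)=\int\!\!\int_{-1/2}^{1/2}J_\ep(y-x-s\ell m)\,ds\,\nu(dz),\qquad\tau[\nu]=S[\nabla U\otimes m\,\nu].
\]
Thus $S[\mu]$ is the polymer concentration and $\tau[\mu]$ is the polymer stress. The force in \eqref{part2} equals $\nabla\cdot\tau[\mu]$.
\item $\cL_\kappa\Psi=\kappa m\cdot\nabla\Psi+\frac12(\Delta\Psi-\nabla U\cdot\nabla\Psi)$, for a matrix $\kappa$ and a function $\Psi(m)$.
\end{itemize}
Writing $W^m$ as an integral along the segment gives, for vector functions $w(y)$ and $\Xi(m)$,
\begin{equation}\label{dual}
\int(w_\ep)^m\cdot\Xi\,d\nu=\int_{\T^N}\nabla w:S[\Xi\otimes m\,\nu]\,dy .
\end{equation}

\begin{defn}\label{def}
The set $\mathcal W$ consists of the pairs $(v,f)$ with $v\in L^\infty_tL^2_x\cap L^2_tH^1_x$, $f\ge0$ and $\int_Bf\,dm=1$ a.e., which have the following properties.
\begin{enumerate}
\item[(1)] System \eqref{fene} and the initial conditions hold in the weak sense, for test functions which are smooth up to $\p B$.
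\item[(2)] For a.e.\ $t$,
\begin{multline*}
\frac12\|v(t)\|^2+\int f(t)\log\frac{f(t)}M\,dz+\int_0^t\Big(\|\nabla v\|^2+\frac12\int f\Big|\nabla_m\log\frac fM\Big|^2dz\Big)ds\\
\le\frac12\|v_0\|^2+\int f_0\log\frac{f_0}M\,dz .
\end{multline*}
\item[(3)] For each $\alpha<b/2$ and a.e.\ $(t,x)$, the function $m\mapsto f(t,x,m)/(b-|m|^2)^\alpha$ is bounded.
\end{enumerate}
\end{defn}

Since $b>2$, property (3) contains the condition $q=0$ of \cite{LS}. We compare a particle configuration with a solution through
\begin{multline*}
\mathsf D(v,f)=\|u-v\|_{L^2(Q)}+\|\nabla u-\nabla v\|_{L^1(Q)}+\|\tau[\mu]-\tau\|_{L^1(Q)}\\
+\int_0^T\|\mu_t-f(t)\|_{H^{-N-1}(\T^N\times\R^N)}\,dt .
\end{multline*}
In all three theorems $\ep$ and $\ell$ depend on $n$, and we assume
\begin{equation}\label{scal}
\ep\to0,\qquad\ell\to0,\qquad n\ge(\ep\ell)^{-K},
\end{equation}
where $K$ is a constant, given by Proposition \ref{red}, which depends only on $N$. Our main result is the following.

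\begin{thm}\label{T1}
Assume \eqref{data}, \eqref{scal} and $\ell/\ep\to0$. Then, for every $T<\infty$,
\begin{equation}\label{conv}
\inf_{(v,f)\in\mathcal W}\mathsf D(v,f)\longrightarrow0\quad\text{in probability}.
\end{equation}
\end{thm}

In particular $\mathcal W$ is not empty. The existence theorem of \cite{M13} is not used in the proof. For other ratios $\ell/\ep$, overcrowding is the only possible obstruction.

\begin{thm}\label{T2}
Assume \eqref{data} and \eqref{scal}. Suppose that, for some constant $\Lambda$, the Lebesgue measure of $\{(t,y)\in Q:S[\mu_t](y)>\Lambda\}$ tends to zero in probability. Then \eqref{conv} holds.
\end{thm}

No such hypothesis is needed while a strong solution exists. The class below is the periodic version of the class of \cite{LS} with $q=0$.

\begin{thm}\label{T3}
Assume \eqref{data} and \eqref{scal}. Let $s>N/2+1$, and let $(\bar v,\bar f)$ solve \eqref{fene} on $[0,T]$ with data $(v_0,f_0)$ and
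\[
\bar v\in C_tH^s_x\cap L^2_tH^{s+1}_x,\qquad\bar f/M\in C_tH^s_xL^2_M\cap L^2_tH^s_xH^1_M .
\]
Then $\mathsf D(\bar v,\bar f)\to0$ in probability.
\end{thm}

We outline the proofs. For a given divergence free field $W$, let $f^W$ be the law of a single dumbbell moving in $W$, and write $W_n=(u_n)_\ep$. We call $(u_n,f_n)$ an \emph{approximate solution sequence} if $u_n\in C_tL^2_x\cap L^2_tH^1_x$ is divergence free, $u_n(0)=v_0$, and
\begin{equation}\label{app}
\begin{gathered}
f_n=f^{W_n},\qquad\p_tu_n+(W_n\cdot\nabla)u_n+\nabla p_n=\Delta u_n+\nabla\cdot\tau[f_n]+e_n,\\
e_n\to0\ \text{ in }L^1_tL^2_x .
\end{gathered}
\end{equation}
Proposition \ref{red} shows that typical samples of \eqref{part} give such sequences. Theorem \ref{comp} shows that such sequences converge to $\mathcal W$ if they are not overcrowded, which proves Theorem \ref{T2}. Lemma \ref{crowd} excludes overcrowding when $\ell\ll\ep$, which proves Theorem \ref{T1}.

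\section{The Fokker-Planck operator}
\subsection{A dumbbell in a given flow}
We have $\Delta U=\frac2b|\nabla U|^2+\frac{Nb}{b-|m|^2}$. Hence, for each $\gamma>2/b$,
\begin{equation}\label{coer}
\gamma|\nabla U|^2-\Delta U\ge c|\nabla U|^2-C,\qquad0\le\Delta U\le C(1+|\nabla U|^2).
\end{equation}
The value $\gamma=1$ is allowed because $b>2$, and it gives
\begin{equation}\label{LU}
\cL_\kappa U\le C(1+|\kappa|^2).
\end{equation}

Let $\vartheta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. If $\Psi\in C^2(\ol B)$ or $\Psi=U$, then $\Psi_R=\Psi\,\vartheta(U/R)$ has compact support in $B$, and uniformly in $R\ge1$
\begin{equation}\label{cut}
|\nabla\Psi_R|\le C(1+|\nabla U|),\qquad|\Delta\Psi_R|\le C(1+|\nabla U|^2).
\end{equation}
By dominated convergence, such $\Psi$ may be used as test functions against any $g$ with $(1+|\nabla U|^2)g\in L^1$. All integrations by parts in $m$ below are justified in this way. In particular, the identity $\int\varphi^2(|\nabla U|^2-\Delta U)M=2\int\varphi\nabla\varphi\cdot\nabla U\,M$ for bounded $\varphi\in H^1_M$, followed by truncation, gives the Hardy inequality
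\begin{equation}\label{hardy}
\int_B|\nabla U|^2\varphi^2M\,dm\le C\int_B(\varphi^2+|\nabla\varphi|^2)M\,dm .
\end{equation}

In the variables $(x,m)$, and with $W$ in place of $u_\ep$, equation \eqref{part1} reads
\begin{equation}\label{sde}
dx=W^x\,dt+\frac\ell2\,dB',\qquad dm=\Big(W^m-\frac12\nabla U\Big)dt+dB'',
\end{equation}
where $B',B''$ are independent Brownian motions. The corresponding operator is
\[
\cM g=\p_tg+W^x\cdot\nabla_xg+W^m\cdot\nabla_mg-\frac12\nabla_m\cdot(\nabla_mg+g\nabla U)-\frac{\ell^2}8\Delta_xg .
\]

\begin{lem}\label{lin}
Let $W\in L^\infty_tC^1_x$ be divergence free. Then \eqref{sde} with initial law $f_0$ has a unique solution, which does not reach $\p B$. Its law has a density $f=f^W$, with $\cM f=0$ and $f/M\in C_tL^2_M\cap L^2_tH^1_M$ in the variables $z$. Moreover,
\begin{gather}
\int_0^T\!\!\int|\nabla U|^2f\le C(1+\|\nabla W\|_{L^\infty}^2),\label{mom}\\
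\Big[\int f\log\frac fM\Big]_0^t+\int_0^t\!\!\int f\Big(\frac12\Big|\nabla_m\log\frac fM\Big|^2+\frac{\ell^2}8|\nabla_x\log f|^2\Big)\le\int_0^t\!\!\int W^m\cdot\nabla U\,f .\label{ent}
\end{gather}
\end{lem}

\begin{proof}
The drift is locally Lipschitz, and $|W^m|\le C\|\nabla W\|_{L^\infty}$. It\^o's formula for $U(m)$ and \eqref{coer} exclude the boundary and give \eqref{mom}, as in \cite{JLL04}.

For $f/M$, the equation $\cM f=0$ is a variational parabolic problem in $H^1_M$ with bounded drift. It therefore has a unique solution in the stated class, which is nonnegative and has mass one. By the superposition principle \cite{Tr}, a probability solution of a Fokker-Planck equation with integrable coefficients is the law of a weak solution of the associated stochastic equation. So this solution is $f^W$. Testing with $\log(\delta+f/M)$ and letting $\delta\to0$ gives \eqref{ent}.
\end{proof}

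\subsection{A barrier}
Fix $\gamma\in(2/b,1)$. Let $\tilde\kappa(t,x)$ be a bounded trace free matrix field with $|\tilde\kappa(t,x)|\le k(t)$, and set
\begin{gather*}
\cP g=\p_tg+\tilde\kappa m\cdot\nabla_mg-\frac12\nabla_m\cdot(\nabla_mg+g\nabla U),\\
G=A(t)e^{-\gamma U},\qquad A(t)=2C_0\exp\Big(C_1\int_0^t(1+k^2)\,ds\Big).
\end{gather*}
Then
\[
\frac{\cP G}G=C_1(1+k^2)-\gamma\,\tilde\kappa m\cdot\nabla U+\frac{1-\gamma}2\big(\gamma|\nabla U|^2-\Delta U\big).
\]
By \eqref{coer} we can fix $C_1$, depending only on $N,b,\gamma$, such that
\begin{equation}\label{super}
\cP G\ge c(1+|\nabla U|^2)G .
\end{equation}
Since $\gamma b/2>1$, the function $|\nabla U|^2G$ is integrable and $(1+U)|\nabla U|G$ is bounded. Whenever $G$ occurs, constants may depend on $\gamma$ and on an upper bound for $A(T)$, but not otherwise on $\tilde\kappa$.

For a $C^2$ function $\phi$, write $\phi^*(y)=y\phi'(y)-\phi(y)$. The chain rule gives
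\begin{equation}\label{chain}
\cM(G\phi(y))=\phi'(y)\cM(Gy)-\phi^*(y)\cM G-G\phi''(y)\Big(\frac12|\nabla_my|^2+\frac{\ell^2}8|\nabla_xy|^2\Big).
\end{equation}
We call $\tilde f\ge0$ a \emph{comparison solution} if $\tilde f(0)\le C_0e^{-U}$, $\tilde f/M\in C_tL^2_M\cap L^2_tH^1_M$, and $\cP\tilde f+\tilde v\cdot\nabla_x\tilde f=0$ for some bounded divergence free $\tilde v$. Apply the analogue of \eqref{chain} to $y=\tilde f/G$, with $\phi$ convex, of linear growth, and vanishing exactly on $(-\infty,\frac12]$. Integrating and using \eqref{super}, we find
\[
\tilde f\le G/2 .
\]

We now fix two $C^2$ functions. The first, $\beta$, is convex, equals $y^2$ for $y\le1$, and is affine for $y\ge2$. The second, $\psi$, is concave and nondecreasing, equals $s$ for $s\le1$, and is constant for $s\ge2$. For $f=f^W$ and a comparison solution $\tilde f$, put
\[
y=\frac{f-\tilde f}G\ge-\frac12,\qquad g=G\,\psi\Big(\frac fG\Big),\qquad\zeta=W^m-\tilde\kappa m .
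\]
Here $\beta^*(y)$ is comparable to $\min(y^2,1)$ and $\beta(y)$ to $\min(y^2,|y|)$. Also $f>G$ implies $y>1/2$. Hence
\begin{equation}\label{elem}
\begin{gathered}
|g-\tilde f|\le CG\sqrt{\beta^*(y)},\qquad0\le f-g\le CG\beta(y),\\
|f-\tilde f|\le CG\big(\beta(y)+\sqrt{\beta(y)}\big).
\end{gathered}
\end{equation}
Since $(1+U)^2G\to0$ at $\p B$, for each $\delta>0$ we have
\begin{equation}\label{interp}
(1+U)^2|\nabla U|^2G^2\beta^*(y)\le\delta(1+|\nabla U|^2)G\beta^*(y)+C_\delta\,G\beta(y).
\end{equation}

\begin{lem}\label{two}
In the sense of distributions,
\begin{multline}\label{low}
\cM(G\beta(y))+\frac12G\beta''(y)|\nabla_my|^2+c(1+|\nabla U|^2)G\beta^*(y)\\
\le-\beta'(y)\cM\tilde f+C|\zeta||\nabla U|G\beta^*(y),
\end{multline}
and
\begin{equation}\label{high}
\cM g\ge-C|\zeta||\nabla U|G\sqrt{\beta^*(y)} .
\end{equation}
Inequality \eqref{low} remains true if $\beta$ is replaced by $\beta_0(y)=\beta(y)-\beta'(2)y$, which is bounded on $[-\frac12,\infty)$.
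\end{lem}

\begin{proof}
We have $\cM G=\cP G+\zeta\cdot\nabla_mG$ and $\cM(Gy)=-\cM\tilde f$. So \eqref{chain} and \eqref{super} give \eqref{low}. The same holds for $\beta_0$, since $\beta_0''=\beta''$ and $\beta_0^*=\beta^*$. For \eqref{high}, apply \eqref{chain} to $\psi(f/G)$. The first term vanishes, the last is nonnegative, and $0\le-\psi^*(f/G)\le C\mathbf 1_{f>G}\le C\sqrt{\beta^*(y)}$.
\end{proof}

\section{The particle system}
In this section $h=\ep\ell$ is small.

\begin{lem}\label{energy}
System \eqref{part} has a unique global solution, and $\mathbb EY\le C$, where
\[
Y=\sup_{t\le T}\|u(t)\|^2+\int_0^T\Big(\|\nabla u\|^2+\int|\nabla U|^2d\mu_t\Big)dt .
\]
\end{lem}

\begin{proof}
The noise is additive. The nonlinear terms are locally Lipschitz when $u$ is measured in $L^2$ and the right side of its equation in $H^{-1}$. So there is a unique adapted solution until $\|u\|+\sum_iU(m_i)$ becomes infinite. By \eqref{dual}, the work of the springs on the solvent cancels the work of the solvent on the springs, and It\^o's formula gives
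\begin{multline*}
d\Big(\frac12\|u\|^2+\int U\,d\mu_t\Big)+\Big(\|\nabla u\|^2+\frac12\int(|\nabla U|^2-\Delta U)\,d\mu_t\Big)dt\\
=\frac1n\sum_i\nabla U(m_i)\cdot dB_i'' .
\end{multline*}
Stop the process, use \eqref{coer} and the Burkholder-Davis-Gundy inequality, and remove the stopping.
\end{proof}

Put $p=N+3$. Let $\mathcal C$ be the set of divergence free fields $V$ with
\[
\|V\|_{L^\infty_tC^1_x}+\|\p_tV\|_{L^2_tL^\infty_x}\le h^{-p}.
\]
The event $\Omega_0=\{Y\le1/h\}$ has probability at least $1-Ch$. On it, $\nabla u+\tau[\mu]-u\otimes u_\ep$ is bounded by $C/h$ in $L^2_tL^1_x$. Convolving \eqref{part2} with $J_\ep$ shows that $W:=u_\ep\in\mathcal C$ on $\Omega_0$.

Below, $f^W$ is the deterministic map of Lemma \ref{lin} evaluated at this random field.

\begin{lem}\label{lln}
For each $q\ge1$ there is $K=K(N,q)$ with the following property. Let $n\ge h^{-K}$, and let $\Theta$ be a Borel map from $\T^N\times B$ to the unit ball of a separable Hilbert space. Then, for small $h$,
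\[
\mathbb P\Big(\Omega_0\cap\Big\{\int_0^T\Big\|\int\Theta\,d\mu_t-\int\Theta f^W(t)\,dz\Big\|\,dt>h^q\Big\}\Big)\le h .
\]
\end{lem}

\begin{proof}
Let $\delta=c_0h^q$, where $c_0$ is a small constant depending on $T$. The elements of $\mathcal C$ are bounded by $Ch^{-p}$ in $C^{1/2}(\ol Q)$. Hence $\mathcal C$ is covered by at most $\exp(h^{-K'})$ uniform balls of radius $\delta\ell$ with centers in $\mathcal C$, where $K'=K'(N,q)$. Fix a center $V$, and let $\Omega_V=\{\|W-V\|_{L^\infty}\le\delta\ell\}$.

On $\Omega_V$ the drifts of \eqref{sde} for $W$ and for $V$, divided by the noise coefficients, differ by a vector of squared length at most $8\delta^2$. For a fixed field $W$ this implies $\|f^W(t)-f^V(t)\|_{L^1}\le C\delta$, by Girsanov's theorem and Pinsker's inequality. We take $c_0$ so small that replacing $f^W$ by $f^V$ changes the integral in the statement by at most $h^q/2$.

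Next apply Girsanov's theorem to all $n$ dumbbells. We remove the difference of the drifts at those times $t$ when $\|W(t)-V(t)\|_{L^\infty}\le\delta\ell$. This gives a probability $\mathbb Q$ and new independent $\mathbb Q$-Brownian motions, with
\[
\mathbb E_{\mathbb Q}(d\mathbb P/d\mathbb Q)^2\le e^{8nT\delta^2}.
\]
Let $\tilde z_i$ solve \eqref{sde} with the field $V$, the new Brownian motions and the data $z_i(0)$. Under $\mathbb Q$ these processes are independent, with marginals $f^V$. On $\Omega_V$ we have $z_i=\tilde z_i$, by pathwise uniqueness.

Consider
\[
Z=\int_0^T\Big\|\frac1n\sum_i\Theta(\tilde z_i(t))-\int\Theta f^V(t)\,dz\Big\|\,dt .
\]
Its $\mathbb Q$-mean is at most $T/\sqrt n$, and it changes by at most $2T/n$ when one path is changed. The bounded differences inequality \cite{Mc} gives $\mathbb Q(Z>h^q/2)\le\exp(-nh^{2q}/32T^2)$, provided $T/\sqrt n\le h^q/4$. By the Cauchy-Schwarz inequality and a sum over $V$, the probability in the statement is at most
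\[
\exp\Big(h^{-K'}+4nTc_0^2h^{2q}-\frac{nh^{2q}}{64T^2}\Big).
\]
It suffices to take $c_0$ small and $K=K'+2q+1$.
\end{proof}

\begin{prop}\label{red}
There is $K=K(N)$ such that, under \eqref{scal}, with probability tending to one,
\[
\int_0^T\Big(\|\tau[\mu_t]-\tau[f^W]\|_{H^1}+\|S[\mu_t]-S[f^W]\|+\|\mu_t-f^W\|_{H^{-N-1}}\Big)dt\le Ch .
\]
\end{prop}

\begin{proof}
Take $q=4p+2$ in Lemma \ref{lln}. The last two terms are covered directly, because $\|S[\delta_z]\|_{H^1}\le Ch^{-p}$ and $\|\delta_z\|_{H^{-N-1}}\le C$.

For the stress, split according to whether $|\nabla U|\le R:=h^{-3p-1}$. The bounded part contributes $Ch^{-p}Rh^q=Ch$. On $\Omega_0$, the bound on $Y$ and \eqref{mom} show that the remaining part contributes at most $Ch^{-p}R^{-1}h^{-2p}=Ch$.
\end{proof}

Choose one sample point for each $n$ in the event of Proposition \ref{red}. Then $(u,f^W)$ is an approximate solution sequence in the sense of \eqref{app}, with $e_n=\nabla\cdot(\tau[\mu]-\tau[f^W])$.

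\section{Coupled system}
Let $(u_n,f_n)$ be an approximate solution sequence, and write $\varrho_n=S[f_n]$ and $\tau_n=\tau[f_n]$. Add \eqref{ent} to the energy identity for $u_n$. By \eqref{dual} the coupling terms cancel. We obtain inequality (2) of Definition \ref{def} for $(u_n,f_n)$, with an error $o(1)$ and with the additional dissipation in $x$. Together with \eqref{hardy}, this gives
\begin{multline}\label{bds}
\sup_t\Big(\|u_n\|^2+\int f_n|\log f_n|\Big)+\int_0^T\|\nabla u_n\|^2\\
+\int_0^T\!\!\int\Big(|\nabla U|^2f_n+\frac{|\nabla_mf_n|^2+\ell^2|\nabla_xf_n|^2}{f_n}\Big)\le C .
\end{multline}

\begin{lem}\label{crowd}
If $\ell/\ep\to0$, then $|\{\varrho_n>\Lambda\}|\to0$ for some constant $\Lambda$.
\end{lem}

\begin{proof}
Compare \eqref{sde}, for $W=W_n$, with the same system in which $W^x$ is replaced by $W(x)$. In the modified system $x$ is uniformly distributed at all times. If $\sqrt b\,\ell\le\ep$, Taylor's formula gives
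\[
\frac{|W^x(z)-W(x)|}\ell\le C\,\frac\ell\ep\,\ep^{-N}\int_{B(x,2\ep)}|\nabla u_n|\,dy .
\]
By Girsanov's theorem and \eqref{bds}, the entropy of the modified path law relative to the original one is at most $C(\ell/\ep)^2$. By Pinsker's inequality, $\rho_n=\int_Bf_n\,dm$ satisfies $\|\rho_n(t)-1\|_{L^1}\le C\ell/\ep$. Finally $\varrho_n(y)\le C\ep^{-N}\int_{B(y,2\ep)}\rho_n$, which is a constant plus a function tending to zero in $L^1(Q)$.
\end{proof}

\begin{thm}\label{comp}
Suppose that $|\{\varrho_n>\Lambda\}|\to0$ for some constant $\Lambda$. Then there are a subsequence and $(v,f)\in\mathcal W$ such that $u_n\to v$ in $L^2$, and $\nabla u_n\to\nabla v$, $f_n\to f$, $\tau_n\to\tau$ in $L^1$.
\end{thm}

We shall use three standard facts.

\smallskip
(F1) A bounded sequence $F_n$ in $L^2$ has a subsequence for which $|F_n|^2\mathbf 1_{|F_n|\le\lambda_n}$ is equi-integrable, for some $\lambda_n\to\infty$; see \cite{FMP}.

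\smallskip
(F2) Let $w$ solve $\p_tw-\Delta w+\nabla p=\nabla\cdot F$, $\nabla\cdot w=0$, $w(0)=0$. The map $F\mapsto\nabla w$ is bounded on $L^r(Q)$ for $1<r<\infty$, and is of weak type $(1,1)$. Indeed, it is bounded on $L^2$, and its kernel $\mathcal K$ consists of second derivatives of the Oseen tensor. Thus $|\p_t^i\nabla^j\mathcal K|\le C(|x|+\sqrt t)^{-N-2-j-2i}$ for $t>0$. H\"ormander's condition for the parabolic distance follows, since the jump at $t=0$ contributes only $R^2\int_{|x|>R}|x|^{-N-2}dx\le C$ at scale $R$. So the Calder\'on-Zygmund theorem applies \cite[Ch.~I]{St}.

\smallskip
(F3) A divergence free field $v\in L^2_tH^1_x$ has a measure preserving flow $X(t,a)$ \cite{DL}. Write $D_tE=\p_tE+\nabla\cdot(vE)$. Suppose that $E\in L^2(Q)$, $R\in L^1(Q)$, and $D_tE\le R$ in distributions, with initial value $E_0\in L^1$. Then, for a.e.\ $a$ and $t$,
\[
E(t,X(t,a))\le E_0(a)+\int_0^tR(s,X(s,a))\,ds .
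\]
This follows by mollifying in $x$ and using the commutator lemma of \cite{DL}.

\begin{proof}[Proof of Theorem \ref{comp}]
We extract subsequences countably many times without mention. A bar denotes the weak limit in $L^1(Q)$ of an equi-integrable sequence.

\smallskip
\noindent\textbf{Step 1 (weak limits).}
By \eqref{bds} and the Aubin-Lions lemma, $u_n\to v$ strongly in $L^2(Q)$ and weakly in $L^2_tH^1_x$. Hence $W_n^x\to v$ in $L^2(Q\times B)$. Put $\kappa=\nabla v$.

Also by \eqref{bds}, $(1+|\nabla U|)f_n$ is equi-integrable. So $f_n\rightharpoonup f$ in $L^1$, and $|\nabla U|^2f\in L^1$. Since $S$ is an average of small translations followed by integration in $m$, the sequences $\tau_n$ and $\varrho_n$ are equi-integrable, with weak limits $\tau$ and $\rho=\int_Bf\,dm$. Thus \eqref{fene1} holds, and the hypothesis gives $\rho\le\Lambda$.

\smallskip
\noindent\textbf{Step 2 (oscillations of the velocity gradient).}
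Let $\chi_n=\mathbf 1_{\varrho_n\le\Lambda}$. If $|\Xi|\le C(1+|\nabla U|)$ and $0\le g_n\le f_n$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{L2}
\chi_n\big|S[\Xi\otimes m\,g_n]\big|^2\le C\Lambda\,S[(1+|\nabla U|^2)f_n],
\end{equation}
and the right side is bounded in $L^1(Q)$. In particular $\chi_n\tau_n$ is bounded in $L^2$. By (F1) it has a truncation $\tau_n^\flat$ with $|\tau_n^\flat|^2$ equi-integrable. The difference $\tau_n-\tau_n^\flat$ lives on a set of vanishing measure, so it tends to zero in $L^1$. Hence $\tau_n^\flat\rightharpoonup\tau$ in $L^2$.

Let $w_n$ solve the Stokes problem in (F2) with $F=\tau_n^\flat-\tau$, and set $a_n=\nabla w_n$. Then $a_n\rightharpoonup0$ and $w_n\to0$ in $L^2$. The right side $F$ is the sum of a sequence bounded in $L^4$ and one which is as small as we please in $L^2$. So $|a_n|^2$ is equi-integrable, by (F2). We define the defect
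\[
\sd=\ol{|a_n|^2}\in L^1(Q).
\]
The associated pressure is bounded in $L^2$. Multiply the Stokes equation by $\varphi w_n$ with $\varphi\in C_c^\infty(Q)$, and pass to the limit. All terms containing an undifferentiated $w_n$ disappear, and $\sd+\ol{a_n:\tau_n^\flat}=0$. The sequence $\chi_n\tau_n-\tau_n^\flat$ is bounded in $L^2$ and lives on a set of vanishing measure. Therefore
\begin{equation}\label{work}
\ol{\chi_n\,a_n:\tau_n}=-\sd .
\end{equation}

The difference $u_n-v-w_n$ solves the Stokes problem with zero initial data. Its forcing is $e_n$ plus the divergence of a sequence tending to zero in $L^1$. By (F2) its gradient tends to zero in measure. Being bounded in $L^2$, it tends to zero in $L^1$:
\begin{equation}\label{rest}
\nabla u_n-\kappa-a_n\to0\quad\text{in }L^1(Q).
\end{equation}
Accordingly we write
\[
W_n^m=\kappa m+\zeta_n^a+\zeta_n^c,\qquad\zeta_n^a=((w_n)_\ep)^m .
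\]
The field $\zeta_n^a$ is divergence free in $m$ and tends weakly to zero in $L^2(Q\times B)$. By Jensen's inequality,
\begin{equation}\label{za}
\ol{\int_B|\zeta_n^a|^2dm}\le C\sd .
\end{equation}
The field $\zeta_n^c$ is bounded in $L^2(Q\times B)$ and tends to zero in $L^1$. So the product of $|\zeta_n^c|$ with any fixed $L^2$ function tends to zero in $L^1$.

\smallskip
\noindent\textbf{Step 3 (equation for the weak limit).}
For $|\Xi|\le C(1+|\nabla U|)$ put
\[
\cJ(\Xi)=\ol{\chi_n\,a_n:S[\Xi\otimes m\,f_n]} .
\]
By \eqref{work}, $\cJ(\nabla U)=-\sd$. Splitting according to the size of $|a_n|$ and using \eqref{L2}, we see that
\begin{equation}\label{mod}
\sup_n\big\|\chi_na_n:S[\Xi\otimes m\,g_n]\big\|_{L^1}\ \text{ is small when }\ \sup_n\big\||\Xi|g_n\big\|_{L^1}\ \text{ is small}.
\end{equation}
We claim that, for $\Psi\in C^2(\ol B)$ and for $\Psi=U$,
\begin{equation}\label{weak}
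D_t\int_B\Psi f\,dm=\int_Bf\,\cL_\kappa\Psi\,dm+\cJ(\nabla\Psi),
\end{equation}
with initial value $\int_B\Psi f_0\,dm$.

First let $\Psi\in C_c^2(B)$. For dyadic $L\ge1$ put $T_L(s)=s/(1+s/L)$. Then
\[
\cM T_L(f_n)=\frac12\Delta U\,T_L^*(f_n)-T_L''(f_n)\Big(\frac12|\nabla_mf_n|^2+\frac{\ell^2}8|\nabla_xf_n|^2\Big).
\]
We have $|T_L^*(s)|\le s\min(1,s/L)$ and $\sum_L|T_L''(s)|\le C/s$. By \eqref{bds}, the $L^1$ norm of the right side on the support of $\Psi$ tends to zero when first $n\to\infty$ and then $L\to\infty$. For the second term this holds because the limits in $n$ are summable in $L$.

Test the equation with $\varphi(t,x)\Psi(m)$, and let $n\to\infty$. As $T_L(f_n)$ is bounded, the term with $\zeta_n^c$ disappears, and the only nontrivial term is the one with $\zeta_n^a$. By \eqref{dual} it equals
\[
\int_Q\varphi\,\chi_n\,a_n:S[\nabla\Psi\otimes m\,T_L(f_n)]+o(1).
\]
Here we moved $\varphi$ outside $S$ and inserted $\chi_n$, which is allowed because $S[\nabla\Psi\otimes m\,T_L(f_n)]$ is bounded. Now let $L\to\infty$. By \eqref{mod} with $g_n=f_n-T_L(f_n)$, this term tends to $\int_Q\varphi\cJ(\nabla\Psi)$. The other terms converge by dominated convergence, since $\rho\le\Lambda$. This proves \eqref{weak} for compactly supported $\Psi$.

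The general case follows from \eqref{cut} and \eqref{mod}. Note that $\int_BUf\,dm\in L^2(Q)$, because $U\le C(1+|\nabla U|)$. Taking $\Psi=1$ and using (F3), we obtain $\rho=1$.

\smallskip
\noindent\textbf{Step 4 (inequalities for the defect).}
Fix $\gamma\in(2/b,1)$. Let $\tilde\kappa(t)$ be a trace free step function, and take $k=|\tilde\kappa|$. Let $\tilde f(t,m)$ solve $\cP\tilde f=0$ with data $0\le\tilde f_0\le C_0e^{-U}$. Neither depends on $x$. We let $\tilde\kappa$ and $\tilde f_0$ range over countable sets which are dense in $L^2$ and $L^1$, respectively.

Define $G$, $y_n$ and $g_n$ as in Section 3, and set
\begin{gather*}
\eta=\ol{\int_BG\beta(y_n)\,dm},\qquad\cD=\ol{\int_B(1+|\nabla U|^2)G\beta^*(y_n)\,dm},\\
E=\ol{\int_BU(f_n-g_n)\,dm},\qquad\tilde\sd=\sd+|\kappa-\tilde\kappa|^2 .
\end{gather*}
We have $\zeta=\zeta_n^\flat+\zeta_n^c$, where $\zeta_n^\flat=\zeta_n^a+(\kappa-\tilde\kappa)m$ is divergence free in $m$. Also $\cM\tilde f=\zeta\cdot\nabla_m\tilde f$. In Lemma \ref{two}, $\zeta_n^c$ multiplies functions dominated by $|\nabla_m\tilde f|+|\nabla U|G$, and later by $U|\nabla U|G$. These are fixed functions in $L^2$, so $\zeta_n^c$ does not contribute to the limit.

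Integrate \eqref{low}, with $\beta_0$, over $B$. Since $\tilde f\le G/2$,
\[
-\int_B\beta_0'(y_n)\zeta_n^\flat\cdot\nabla_m\tilde f=\int_B\tilde f\beta''(y_n)\zeta_n^\flat\cdot\nabla_my_n\le\frac12\int_BG\beta''(y_n)|\nabla_my_n|^2+C\int_B|\zeta_n^\flat|^2 .
\]
The term $C|\zeta_n^\flat||\nabla U|G\beta^*(y_n)$ is handled by Young's inequality. As $\beta_0$ is bounded, we can pass to the limit in the transport term. As $\rho=1$, the limit of $\int_BG\beta_0(y_n)\,dm$ differs from $\eta$ by a constant. With \eqref{za} we obtain
\begin{equation}\label{A}
D_t\eta+c\,\cD\le C_2\,\tilde\sd,\qquad\eta|_{t=0}\le C\|f_0(x,\cdot)-\tilde f_0\|_{L^1(B)} .
\end{equation}

Next test \eqref{high} with $U$ and pass to the limit, using $0\le g_n\le2G$. This gives
\[
D_t\,\ol{\int_BUg_n}\ge\ol{\int_Bg_n\cL_\kappa U}+\ol{\int_Bg_n\,\zeta_n^a\cdot\nabla U}-C\,\ol{\int_B|\zeta_n^\flat|\,U|\nabla U|G\sqrt{\beta^*(y_n)}} .
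\]
In the middle term we may replace $g_n$ by $g_n-\tilde f$, because $\zeta_n^a\rightharpoonup0$. Subtract this inequality from \eqref{weak} with $\Psi=U$, and recall that $\cJ(\nabla U)=-\sd$. By \eqref{LU} and \eqref{elem},
\[
D_tE+\sd\le C(1+|\kappa|^2)\eta+C\,\ol{\int_B(|\zeta_n^a|+|\zeta_n^\flat|)(1+U)|\nabla U|G\sqrt{\beta^*(y_n)}} .
\]
Young's inequality, \eqref{za} and \eqref{interp} now give, for any $\delta>0$,
\begin{equation}\label{B}
D_tE+\sd\le\frac14\tilde\sd+\delta\cD+C_\delta(1+|\kappa|^2)\eta,\qquad E|_{t=0}=0 .
\end{equation}
Take $\lambda=1/(4C_2)$ and $\delta=c\lambda$. Adding $\lambda$ times \eqref{A} to \eqref{B}, we arrive at
\begin{equation}\label{AB}
D_t(E+\lambda\eta)+\frac12\sd\le C(1+|\kappa|^2)\eta+\frac12|\kappa-\tilde\kappa|^2 .
\end{equation}
Here $\eta$ is bounded, and $0\le E\in L^2(Q)$.

\smallskip
\noindent\textbf{Step 5 (the defect vanishes).}
Apply (F3) to \eqref{AB}, for all our countably many choices of $(\tilde\kappa,\tilde f_0)$. For a.e.\ $a$ the function $\kappa_a(t)=\kappa(t,X(t,a))$ belongs to $L^2(0,T)$. By Gronwall's inequality, for a.e.\ $t$,
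\[
\eta(t,X(t,a))+\int_0^t\sd(s,X(s,a))\,ds\le C_a\Big(\|f_0(a,\cdot)-\tilde f_0\|_{L^1}+\|\kappa_a-\tilde\kappa\|_{L^2}^2\Big).
\]
The constant $C_a$ depends only on upper bounds for $\|\kappa_a\|_{L^2}$ and $\|\tilde\kappa\|_{L^2}$, since the latter controls $A(T)$.

For this fixed $a$, let $\tilde\kappa\to\kappa_a$ and $\tilde f_0\to f_0(a,\cdot)$. The function $\sd$ does not depend on these choices, so it vanishes along the trajectory. The same is true of $\ol{\int_B|f_n-f|}$, because by \eqref{elem}
\[
\ol{\int_B|f_n-f|}\le2\,\ol{\int_B|f_n-\tilde f|}\le C(\eta+\sqrt\eta).
\]
Since $X$ preserves measure, $a_n\to0$ in $L^2$ and $f_n\to f$ in $L^1$. Hence $\tau_n\to\tau$ in $L^1$, and $\nabla u_n\to\nabla v$ in $L^1$ by \eqref{rest}.

Now $\cJ=0$, and \eqref{weak} is the weak form of \eqref{fene2}. Property (2) of Definition \ref{def} follows by lower semicontinuity. Along each good trajectory $f$ is a limit of functions $\tilde f\le A(T)e^{-\gamma U}$ with $A(T)$ bounded. Letting $\gamma$ run through a sequence tending to $1$ gives property (3).
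\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Suppose that \eqref{conv} fails. Then, for some $\delta>0$ and along a subsequence, the infimum exceeds $\delta$ with probability at least $\delta$. For large $n$ we can choose a sample point which lies in this event and in the event of Proposition \ref{red}. In the case of Theorem \ref{T2}, we can also require that $|\{S[\mu]>\Lambda\}|\to0$ along the chosen points.

We obtain an approximate solution sequence. It satisfies the hypothesis of Theorem \ref{comp}: by Lemma \ref{crowd} in the case of Theorem \ref{T1}, and by Proposition \ref{red}, with $\Lambda+1$ in place of $\Lambda$, in the case of Theorem \ref{T2}. Theorem \ref{comp} and Proposition \ref{red} then give $(v,f)\in\mathcal W$ with $\mathsf D(v,f)\to0$ along a further subsequence. This is a contradiction.
\end{proof}

\section{A further look at $\ell\gtrsim\ep$}
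When the limit has a bounded velocity gradient, one barrier serves all points $x$. The estimates can then be integrated over the torus, and no bound on the concentration is needed.

\begin{proof}[Proof of Theorem \ref{T3}]
As above, it suffices to prove that every approximate solution sequence converges to $(\bar v,\bar f)$. In Section 3 take $\tilde\kappa=\nabla\bar v$, $k=\|\nabla\bar v\|_{L^\infty}$ and $\tilde f=\bar f$. Put $w=u_n-\bar v$ and $\zeta^\flat=(w_\ep)^m$. Then $\zeta-\zeta^\flat\to0$ uniformly, and $\int|\zeta^\flat|^2dz\le C\|\nabla w\|^2$.

Let $\eta_n(t)$, $\cD_n(t)$ and $E_n(t)$ be the integrals over $\T^N\times B$ of the integrands used in Step 4. Below, $o(1)$ refers to $L^1(0,T)$.

We now have
\[
\cM\bar f=\zeta\cdot\nabla_m\bar f+(W_n^x-\bar v)\cdot\nabla_x\bar f-\frac{\ell^2}8\Delta_x\bar f .
\]
The last term tends to zero in $L^1$. For the middle one, we use $|\beta'|^2\le C\beta$ and Sobolev's inequality in $x$ for each $m$:
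\begin{align*}
\int|\beta'(y_n)||W_n^x-\bar v||\nabla_x\bar f|\,dz
&\le C\eta_n+C\int_B\|W_n^x-\bar v\|_{L^2_x}^2\,\frac{\|\bar f\|_{H^s_x}^2}{M}\,dm\\
&\le C\eta_n+C\|w\|^2+o(1).
\end{align*}
The first term is treated as in Step 4. So \eqref{low} gives
\[
\eta_n'+c\,\cD_n\le C_2\|\nabla w\|^2+C(\eta_n+\|w\|^2)+o(1).
\]

Test $\cM f_n=0$ and \eqref{high} with $U$, and subtract. Write $f_n-g_n=(f_n-\bar f)-(g_n-\bar f)$ in the term containing $\zeta^\flat$. Then \eqref{LU}, \eqref{elem} and \eqref{interp} give
\[
E_n'\le\int(f_n-\bar f)\,\zeta^\flat\cdot\nabla U\,dz+\frac14\|\nabla w\|^2+\delta\cD_n+C_\delta\eta_n+o(1).
\]

Finally, subtract the two momentum equations and test with $w$. The convection terms contribute $\int((W_n-\bar v)\cdot\nabla)\bar v\cdot w$. Moreover $\tau[\bar f]$ converges in $L^2$ to the stress of $\bar f$. By \eqref{dual},
\[
\frac12\frac d{dt}\|w\|^2+\|\nabla w\|^2\le C\|w\|^2-\int(f_n-\bar f)\,\zeta^\flat\cdot\nabla U\,dz+o(1).
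\]
The two integrals cancel in the sum. With $\lambda=1/(4C_2)$ and $\delta=c\lambda$, Gronwall's inequality for $\frac12\|w\|^2+E_n+\lambda\eta_n$ gives $w\to0$ in $L^\infty_tL^2_x\cap L^2_tH^1_x$ and $\eta_n\to0$ uniformly. By \eqref{elem}, $f_n\to\bar f$ in $L^1$. By \eqref{bds} the stresses converge as well.
\end{proof}

\begin{rmk}
The proof shows that $\varrho_n\to1$ in $L^1$. So the hypothesis of Theorem \ref{T2} holds as long as a strong solution exists. Without that hypothesis we lose \eqref{L2}. The stress is then not known to be bounded in $L^2$, even outside a small set, and we cannot prove the identity \eqref{work}.
\end{rmk}

\section{Conclusion}
We have derived the FENE dumbbell model from a system of Brownian dumbbells coupled to a viscous solvent. For $b>2$ and $\ell\ll\ep$ the derivation holds for all time and for large data. The limit is a weak solution which satisfies the free energy inequality, and the velocity gradient and the stress converge strongly. The boundary condition of Liu and Shin comes out of the limit, in the stronger form $f=O(d^\alpha)$ for all $\alpha<b/2$, where $d=\sqrt b-|m|$.

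Several questions remain. The convergence is to the set of weak solutions, whose uniqueness and regularity are not addressed here. When $\ell/\ep$ does not tend to zero, the result beyond the first singular time is conditional on the absence of overcrowding. The exponent $K$ in \eqref{scal} is large, so the near-field hydrodynamics of individual beads is not resolved. The range $b\le2$ is not treated.

\end{document}
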